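\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\coker}{coker}
\def\St{\mathrm{St}}
\def\kk{\Bbbk}
\def\T{\mathcal T}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\bi{\mathbf i}\def\bj{\mathbf j}\def\bk{\mathbf k}
\def\bs{\mathbf s}\def\bt{\mathbf t}\def\bw{\mathbf w}\def\bg{\mathbf g}
\renewcommand{\labelenumi}{\rm(\alph{enumi})}

\begin{document}
\title[The Humphreys--Verma conjecture]{Counterexamples to the Humphreys--Verma conjecture and to the tilting module conjecture in type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
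In this paper, we disprove the Humphreys--Verma conjecture. For every prime $p\ge 13$ and every $N\ge 2p$, the first Frobenius kernel of $SL_N$ in characteristic $p$ has a principal indecomposable module which does not extend to $SL_N$. We also prove that Donkin's tilting module conjecture fails for $SL_N$ whenever $p$ is odd and $N\ge 2p$. Via Schur--Weyl duality, both results are reduced to intersection numbers on certain quiver Grassmannians.
\end{abstract}
\sloppy\maketitle

\section{Introduction}

Let $G$ be a simply connected semisimple group in characteristic $p$, with Coxeter number $h$ and first Frobenius kernel $G_1$. In 1973, Humphreys and Verma~\cite{HV} proposed that every principal indecomposable $G_1$-module extends to $G$. This was proved by Ballard~\cite{Ba} for $p\ge 3h-3$ and by Jantzen~\cite{Ja1} for $p\ge 2h-2$. Parshall and Scott~\cite{PS} showed that, for any $p$, a suitable direct sum of copies of such a module extends. In \cite{Dk}, Donkin made the stronger conjecture that an extension is always given by an indecomposable tilting module.

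Tilting modules for general linear groups control many decomposition numbers. For example, Rui and Song~\cite{RS} expressed those of quantized walled Brauer algebras as multiplicities of Weyl modules in tilting modules. Donkin's conjecture would give a tensor product formula for tilting modules in characteristic $p$, and would identify some of these multiplicities with decomposition numbers of baby Verma modules.

Bendel, Nakano, Pillen and Sobaje proved Donkin's conjecture for $p\ge 2h-4$~\cite{BNPS3} and for $SL_4$~\cite{BNPS1}. They also found counterexamples, with $p=2$ or $3$, in all types other than $A_n$ and $B_2$~\cite{BNPS0,BNPS2}. See \cite{BNPS4} for a recent account. As far as we know, Donkin's conjecture has remained open in type $A$, and no counterexample to the Humphreys--Verma conjecture was known in any type.

The aim of this paper is to settle both problems. Suppose $N\ge 2p$. We prove that Donkin's conjecture fails for $SL_N$ if $p\ge 3$ (Theorem~\ref{tmc}), and that the Humphreys--Verma conjecture fails for $SL_N$ if $p\ge 13$ (Theorem~\ref{hv}). The smallest case of the first result is $SL_6$ with $p=3$. Since both conjectures fail at $p=h/2$, the known linear bounds on $p$ are optimal up to a constant factor.

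As in \cite{RS}, we use Schur--Weyl duality and singular vectors in a tensor product, but we transfer information from the centralizer algebra to the group. The singular vectors are described by the method of Arakawa and Suzuki~\cite{AS}. They yield the imaginary tensor space of Kleshchev and Muth~\cite{KM}, which carries an action of a symmetric group $\mathfrak S_r$ and has a realization in cohomology. In the spirit of \cite{JMW,Wi}, the multiplicity of a certain $G_1$-summand is then the rank of multiplication by an Euler class. We study the way in which $\mathfrak S_r$ acts on this map. Donkin's conjecture forces the map to split equivariantly. When $r=p$, the Humphreys--Verma conjecture forces it to be formal as a complex of $\mathfrak S_p$-modules. We give examples in which these properties fail.

The paper is organized as follows. In section~2, we recall the action of Khovanov--Lauda--Rouquier algebras on tilting modules. In section~3, we describe singular vectors, and in section~4 we compute the required intersection numbers. Donkin's conjecture is treated in section~5. In section~6, we study minimal tilting complexes of $G_1$-projective modules. They are applied to the Humphreys--Verma conjecture in section~7.

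\section{Tilting modules and the Khovanov--Lauda--Rouquier algebra}

Throughout, $\kk$ is an algebraically closed field of odd characteristic $p$, and modules are finite dimensional. From now on $G=GL_N$, with natural module $V$, diagonal torus $\mathbb T$ and triangular nilpotent subalgebras $\mathfrak n^\pm$. We identify $\Gamma=G/G_1$ with $GL_N$, and write $W^{(1)}$ for the inflation of a $\Gamma$-module $W$. Let $L(\lambda)$ and $T(\lambda)$ be the simple and the indecomposable tilting module of highest weight $\lambda$. Put
$$\sigma=(p-1)(N,N-1,\dots,1),\qquad \St=L(\sigma)=T(\sigma).$$

We use the following facts from \cite[II.10, II.11, II.E]{Ja}. Tilting modules are determined by their characters, are fixed by contravariant duality, and are preserved by tensor products and by restriction to Levi subgroups. The module $T(\lambda)$ is projective (equivalently, injective) over $G_1$ if and only if $\lambda-\sigma$ is dominant. The functor $W\mapsto \St\otimes W^{(1)}$ is an equivalence onto a direct summand of the category of $G$-modules. Both this functor and $\Hom_{G_1}(\St,-)$ preserve tilting modules.

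Every indecomposable $SL_N$-module extends to $G$. So the two conjectures for $SL_N$ give the following statements for $G$. The last part of (TM) is \cite[Proposition~2.1]{Dk}.
\begin{itemize}
\item[(TM)] If $\mu$ is restricted, then the $G_1$-socle of $T(\sigma+\mu)$ is $L(\sigma+w_0\mu)$, and $T(\sigma+\mu+p\nu)\cong T(\sigma+\mu)\otimes T(\nu)^{(1)}$ for all dominant $\nu$.
\item[(HV)] For each restricted simple $G$-module $L$, the injective hull of $L$ over $G_1\mathbb T$ is the restriction of a $G$-module $\tilde Q(L)$.
\end{itemize}
For such an $L$, we write $m_L(Y)=\Hom_{G_1}(L,Y)$. It is a $\Gamma$-module if $Y$ is a $G$-module.

We consider words in the letters $0,1,\dots,l$, where $l=p-1$, and regard letters as elements of $\mathbb Z/p$. The \textsf{content} of a word is $(n_0,\dots,n_l)$, where $n_i$ is the number of letters $i$. Let $\delta=(1,\dots,1)$. The content of $\mu\in\mathbb N^N$ is the sum of the contents of the words $(0,1,\dots,\mu_a-1)$, $1\le a\le N$.

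The degenerate affine Hecke algebra acts on $Y\otimes V^{\otimes d}$ for any $G$-module $Y$. Let $F_iY$ be the generalized $i$-eigenspace of $\sum e_{ab}\otimes e_{ba}$ on $Y\otimes V$. On Weyl characters, $F_i\chi(\lambda)=\sum\chi(\lambda+\varepsilon_a)$, summed over those $a$ with $\lambda_a+1-a\equiv i$~\cite[\S7.5]{CR}. Note that $\sigma_a+1-a\equiv0$ for all $a$. For $\bi=i_1\cdots i_d$, put
$$F_\bi=F_{i_d}\cdots F_{i_1},\qquad X_\bi=F_\bi\St.$$

Let $R=\bigoplus_\alpha R_\alpha$ be the Khovanov--Lauda--Rouquier algebra of the cyclic quiver with $p$ vertices, where $\alpha$ runs over contents. It has generators $1_\bi$, dots $y_s$ and crossings $\psi_s$. By \cite{BK,Ro}, modules for the degenerate affine Hecke algebra with eigenvalues in $\mathbb Z/p$ are the same as $R$-modules with nilpotent dots, compatibly with the induction product $\circ$. In particular, $1_\bj R1_\bi$ acts by natural transformations $F_\bi\to F_\bj$. These functors and transformations commute with $-\otimes W^{(1)}$, since $\operatorname{Lie}G$ kills $W^{(1)}$.

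We need the following standard facts; see \cite[\S2]{KL} and \cite[\S3.7]{Kl}.
\begin{itemize}
\item[(R1)] $R_{\alpha+\beta}1_{\alpha,\beta}$ is a free right $R_\alpha\otimes R_\beta$-module on the shuffle crossings. The mirror statement holds for $1_{\alpha,\beta}R_{\alpha+\beta}$.
\item[(R2)] $1_{\alpha',\beta'}R1_{\alpha,\beta}$ is spanned by elements $(a'\otimes b')\tau(a\otimes b)$, where $\tau$ is the crossing from a word $\bs_1\bs_2\bt_1\bt_2$ to $\bs_1\bt_1\bs_2\bt_2$, and $\bs_1\bs_2$, $\bs_1\bt_1$ have contents $\alpha$, $\alpha'$.
\item[(R3)] Let $\psi$ be a reduced product of crossings in which no equal letters cross, and let $\psi'$ be the reversed product. Then $\psi'\psi=\pm\prod(y_s-y_t)$, over the crossing pairs of strands whose letters differ by $\pm1$.
\item[(R4)] $M'\circ M\cong\Coind(M\boxtimes M')$. So duality reverses induction products.
\end{itemize}

\begin{Lemma}\label{basic}
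\begin{enumerate}
\item If $X_\bi\neq0$, then the content of $\bi$ is weakly decreasing.
\item The indecomposable summands of the $X_\bi$ with $\bi$ of content $\alpha$ are exactly the $T(\sigma+\mu)$, where $\mu\in\mathbb N^N$ is a partition of content $\alpha$.
\item If $\bw$ has content $r\delta$, then $X_\bw=\St\otimes W_\bw^{(1)}$, where $W_\bw$ is a polynomial tilting module of degree $r$, and $X_{\bw\bi}=X_\bi\otimes W_\bw^{(1)}$. Every indecomposable polynomial tilting module is a summand of some $W_\bw$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The Weyl factors of $X_\bi$ have highest weights $\sigma+\mu$, where $\mu\in\mathbb N^N$ has the content of $\bi$. Since $X_\bi$ is $G_1$-projective, this gives (a), one half of (b), and the first assertion of (c). Comparing characters, we see that $X_{0^r}$ is a sum of $r!$ copies of $\St\otimes\Lambda^rV$, and that $W_{0^r1^r\cdots l^r}$ is a sum of $(r!)^p$ copies of $\Lambda^rV$. The rest follows because, for a partition $\mu$, the module $T(\mu)$ is a summand of a tensor product of exterior powers, and $T(\sigma+\mu)$ is a summand of $\St\otimes T(\mu)$.
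\end{proof}

\begin{Prop}\label{full}
If $\bi$ and $\bj$ have the same content, then $1_\bj R1_\bi\to\Hom_G(X_\bi,X_\bj)$ is surjective.
\end{Prop}

\begin{proof}
The partition $\sigma$ is a $p$-core. So there are a word $\bs$ and maps $\iota:\St\to F_\bs\kk$ and $\pi:F_\bs\kk\to\St$ with $\pi\iota=1$. By Schur--Weyl duality~\cite{DP}, every map $X_\bi\to X_\bj$ has the form $F_\bj(\pi)\,\Phi\,F_\bi(\iota)$ with $\Phi\in1_{\bs\bj}R1_{\bs\bi}$.

Expand $\Phi$ by (R2), and consider a term which contributes. The words $\bs_2$ and $\bt_1$ have a common content $(n_0,\dots,n_l)$, which is weakly decreasing since $X_{\bt_1}\ne0$. Let $\chi(\lambda)$ occur in $F_{\bs_1}\kk$. For $1\le i\le l$, the number of $a$ with $\lambda_a+1-a\equiv i$ is $n_i-n_{i-1}$. So all $n_i$ are equal, and $\lambda$ has $p$-core $\sigma$. As $|\lambda|\le|\sigma|$, the words $\bs_2$ and $\bt_1$ are empty. The term is therefore of the form $a\otimes b$, and $\pi a\iota$ is a scalar.
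\end{proof}

\section{Singular vectors of $\St\otimes V^{\otimes d}$}

In this section, we describe the $\mathfrak n^+$-invariants and the $\mathfrak n^-$-coinvariants of $\St\otimes V^{\otimes d}$ as $R$-modules. Let $S(n)$ be the one-dimensional $R$-module with word $(0,1,\dots,n-1)$, and put $M_r=S(p)^{\circ r}$.

\begin{Prop}\label{sing}
For $\mu\in\mathbb N^N$, there are isomorphisms of $R$-modules
\begin{align*}
\textstyle\bigoplus_\bi(X_\bi/\mathfrak n^-X_\bi)_{\sigma+\mu}&\cong S(\mu_1)\circ\cdots\circ S(\mu_N),\\
\textstyle\bigoplus_\bi(X_\bi^{\mathfrak n^+})_{\sigma+\mu}&\cong S(\mu_N)\circ\cdots\circ S(\mu_1).
\end{align*}
\end{Prop}

\begin{proof}
We follow \cite{AS}. Let $d=|\mu|$. Over the restricted enveloping algebra of $\mathfrak n^-$, the module $\St$ is free on a highest weight vector $v^+$. So the first space is $v^+\otimes(V^{\otimes d})_\mu$. It is generated over $\kk\mathfrak S_d$ by the class $u$ of $v^+\otimes v_1^{\otimes\mu_1}\otimes\cdots\otimes v_N^{\otimes\mu_N}$.

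Suppose that position $s$ holds the $c$-th copy of $v_a$. The $s$-th polynomial generator of the Hecke algebra is $\Omega_{0s}+\sum_{t<s}(t,s)$, where $\Omega=\sum e_{ab}\otimes e_{ba}$. In the coinvariants, we can move $e_{ab}$ with $b<a$ from $v^+$ to the other factors. This gives $\Omega_{0s}u=(\sigma_a+1-a)u-\sum_t(t,s)u$, where $t$ runs over the positions holding some $v_b$ with $b<a$. So the generator acts on $u$ by $c-1$. Frobenius reciprocity and a dimension count give the first isomorphism.

The Hecke generators are self-adjoint for the contravariant form on $\St\otimes V^{\otimes d}$. So the second module is dual to the first, and (R4) applies.
\end{proof}

Consider the quiver with arrows $0\to1\to\cdots\to l$ and $0\to l$. A general complex representation of dimension $r\delta$ has $\mathbb C^r$ at each vertex, a general matrix $D$ on the arrow $0\to l$, and the identity on the other arrows. For a word $\bw$ of content $r\delta$, let $\B_\bw$ be the variety of its composition series whose factors, read from the top, are given by $\bw$.

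The variety $\B_\bw$ is smooth and projective, since it is a general fiber of a projective morphism from a smooth variety. The centralizer of $D$ is a torus with finitely many fixed points on $\B_\bw$. They correspond to the ways of writing $\bw$ as a shuffle of $r$ labelled copies of $\bg=(0,1,\dots,l)$. All cohomology is taken with coefficients in $\kk$.

\begin{Prop}\label{geom}
We have $M_r\cong\bigoplus_\bw H^*(\B_\bw)$, where the dots act, up to sign, as the first Chern classes of the tautological line bundles. The monodromy in $D$ factors through the group $\mathfrak S_r$ permuting the eigenlines of $D$, and it commutes with $R$.
\end{Prop}

\begin{proof}
The algebra $R_{r\delta}$ is the equivariant extension algebra of the direct sum of Lusztig's sheaves attached to complete flags. This is proved in \cite{VV}, and in \cite{Ma} for arbitrary coefficients. So $R_{r\delta}$ acts on the stalk $\mathcal M=\bigoplus H^*(\B_\bw)$, with dots as stated, and commutes with the monodromy. By the Bia{\l}ynicki-Birula decomposition, $\dim1_\bw\mathcal M=\dim1_\bw M_r$ for all $\bw$.

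The variety $\B_{\bg^r}$ is the set of $r!$ orderings of the eigenlines. Any one of its points spans a copy of $S(p)^{\boxtimes r}$, so we get a map $M_r\to\mathcal M$. Forget the steps of the flag which lie inside two consecutive copies of $\bg$. Pushing forward and pulling back along this map gives an endomorphism of Lusztig's sheaf, hence an element of $R$. It acts on $1_{\bg^r}\mathcal M$ as $1+s$, where $s$ is an adjacent transposition of the orderings. So $M_r\to\mathcal M$ is bijective on the word space of $\bg^r$.

Since $M_r$ is self-dual and generated by this word space, each of its non-zero submodules meets it. Hence the map is injective, and therefore bijective. Finally, the monodromy factors through $\mathfrak S_r$ because it does so on $1_{\bg^r}\mathcal M$.
\end{proof}

\section{Intersection numbers on quiver Grassmannians}

For $0\le n<r$, let
$$B=B(n,r)=\{F\subset U\subseteq\mathbb C^r\mid \dim F=n,\ \dim U=n+1,\ DF\subset U\},$$
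and consider the word
\begin{equation}\label{word}
\bj=0^{r-n}1^{r-n}\cdots(l-1)^{r-n}\,l^{r-n-1}\;0^n1^n\cdots(l-1)^n\,l^{n+1}.
\end{equation}
Let $B'\to B$ be any bundle of partial flags in $U$. The last $n+1$ letters of $\bj$ give a complete flag in $U$, and $\B_\bj\to B'$ is an iterated projective bundle. So $B$ is smooth, and
\begin{equation}\label{copies}
1_\bj M_r\text{ is a direct sum of copies of }H^*(B'),
\end{equation}
compatibly with $\mathfrak S_r$ and with multiplication by $H^*(B')$.

Let $E_a\subset B$ be the locus where $F$ contains the $a$-th eigenline. Then $E_a\cong B(n-1,r-1)$, and $E_a\cap E_b\cong B(n-2,r-2)$ for $a\ne b$. The monodromy permutes the $E_a$. Put $x_0=c_1((U/F)^*)$. Let $g(u_1,\dots,u_n;u)$ be an integral polynomial which is symmetric in $u_1,\dots,u_n$. It gives a class on $B$ by evaluation at the Chern roots of $F^*$ and at $x_0$. We write $g_i=g(1^{n-i},0^i;1)$.

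\begin{Lemma}\label{int}
Suppose $2\le n\le r-2$, $n<p$ and $p\mid r$.
\begin{enumerate}
\item $E_1,\dots,E_r,x_0$ form a basis of $H^2(B)$, and $\sum_aE_a=c_1(F^*)-nx_0$.
\item For $g$ homogeneous of degree $r-1$, $r-2$, $r-3$ respectively, and for $a\ne b$, we have in $\kk$
$$\int_Bg=g_0,\qquad\int_BE_ag=\sum_{i\ge1}g_i,\qquad\int_BE_aE_bg=\sum_{i\ge2}(i-1)g_i.$$
\end{enumerate}
\end{Lemma}

\begin{proof}
The torus fixed points are the pairs $(J,t)$, where the $n$-subset $J$ gives $F$ and $J\sqcup\{t\}$ gives $U$. Let $z_1,\dots,z_r$ be the weights of $(\mathbb C^r)^*$. The tangent weights at $(J,t)$ are $z_a-z_t$ for $a\in J$, and $z_t-z_c$ for $c\notin J\cup\{t\}$. In particular, $\dim B=r-1$, and the divisors $E_a$ meet transversally. At $(J,t)$, the class $x_0$ restricts to $z_t$. The class $E_a$ restricts to $z_a-z_t$ if $a\in J$, and to $0$ otherwise. This gives the formula for $\sum E_a$.

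Take $z_1<\dots<z_r$. The fixed points with exactly one positive tangent weight have $t=n+2$ or $t=n$, and there are $n+1$ and $r-n$ of them respectively. So $\dim H^2(B)=r+1$. A class $\sum c_aE_a+c_0x_0$ has degree $\sum_{a\in J\cup\{t\}}c_a-c_0$ on an invariant curve through $(J,t)$ along which $U$ is constant. It has degree $c_0-\sum_{a\in J}c_a$ on one along which $F$ is constant. If all these degrees vanish, so do all the coefficients. This proves (a).

By the localization formula,
$$\int_Bg=(-1)^n\sum_t\frac{\sum_{J\not\ni t}g(z_J;z_t)}{\prod_{c\ne t}(z_t-z_c)}.$$
Modulo symmetric polynomials of positive degree in $z_1,\dots,z_r$, we have $\prod_{c\neq t}(1+s\phi(z_c))\equiv(1+s\phi(0))^r/(1+s\phi(z_t))$ for any polynomial $\phi$. Taking the coefficient of $s^n$ shows that the numerator above is congruent to $z_t^{r-1}\sum_i(-1)^{n-i}\binom rig_i$. Hence, for any $0\le n<r$,
$$\int_{B(n,r)}g=\sum_{i=0}^n(-1)^i\binom rig_i.$$
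This is a form of Klyachko's formula~\cite{Ky}. Apply it to $B$, $E_a$ and $E_a\cap E_b$. For $0\le i<p$, the numbers $(-1)^i\binom ri$, $(-1)^i\binom{r-1}i$ and $(-1)^i\binom{r-2}i$ are congruent to $\delta_{i,0}$, $1$ and $i+1$. This proves (b).
\end{proof}

\begin{Prop}\label{first}
Let $n=2$ and $r=2p$. Let $B'$ be the bundle of planes $U_2\subset U$, and let $f=c_2(U_2^*)^p$. Then the class of a point lies in $fH^*(B')$, but not in $f\cdot H^*(B')^{\mathfrak S_r}$.
\end{Prop}

\begin{proof}
Since $\dim B'=2p+1$, only $H^2(B')$ matters. It has the basis $E_1,\dots,E_r,x_0,c_1(U_2^*)$. The classes $f$ and $c_1(U_2^*)f$ push forward to the Schur polynomials $s_{(p-1,p-1)}(U^*)$ and $s_{(p,p-1)}(U^*)$. By Lemma~\ref{int},
$$\int E_af=1,\qquad\int x_0f=\frac{p(p+1)}2=0,\qquad\int c_1(U_2^*)f=p(p+2)=0.$$
The invariants in $H^2(B')$ are spanned by $\sum E_a$, $x_0$ and $c_1(U_2^*)$, and $f$ kills all three.
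\end{proof}

For $t=(t_1,\dots,t_m)\in\mathbb Z^m$ with $m\le p-3$, define elements of $\kk$ by
$$\Delta(t)=\prod_{i<j}\frac{t_i-t_j}{j-i},\qquad\Pi(t)=\frac{\prod_it_i}{m!},\qquad\Pi'(t)=\frac{\prod_i(t_i+1)}{(m+1)!}.$$

\begin{Lemma}\label{numbers}
If $p\ge13$, there are integers $m\le p-3$ and $p-2\ge t_1>\dots>t_m\ge2$ such that
$$\sum_it_i=p-3+\binom{m+1}2,\qquad\Pi(t)=-2,\qquad2\Pi'(t)\ne-1.$$
\end{Lemma}

\begin{proof}
For $p\ge41$, take $m=15$ and
$$t=\Big(\frac{p+3}2,\frac{p-5}2,16,14,13,12,\dots,4,3\Big).$$
Then $\sum t_i=p+117$, $\Pi(t)=-\frac{15}4\cdot\frac{16}{30}=-2$, and $2\Pi'(t)=-\frac{15}2\cdot\frac{17}{96}=-\frac{85}{64}\neq-1$. The other primes are covered by the following table.
$$\begin{array}{c|c|c}
p&t&2\Pi'(t)\\\hline
13&(7,6,5,2)&9\\
17&(10,7,5,2)&6\\
19&(11,6,5)&4\\
23&(14,8,4)&16\\
29&(19,9,4)&6\\
31&(15,11,10,2)&25\\
37&(24,11,5)&2
\end{array}$$
Here $\Pi(t)=-2$ means that $p$ divides $\prod t_i+12$ if $m=3$, and $\prod t_i+48$ if $m=4$.
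\end{proof}

A bounded complex of $\kk\mathfrak S_p$-modules is called \textsf{formal} if it is isomorphic to its cohomology in the derived category. For a two-term complex, this means that the associated class in $\Ext^2(\coker,\ker)$ is zero. So formality passes to direct summands of two-term complexes.

\begin{Prop}\label{second}
Let $t$ be as in Lemma~\ref{numbers}, and let $n=m+1$ and $r=p$. Let $B'$ be the bundle of flags $U_1\subset\dots\subset U_m\subset U$ with $\dim U_s=s$. Put $x_s=c_1((U_s/U_{s-1})^*)$ and $f=\prod_{s=1}^mx_s^{t_s+1}$. Then the two-term complex $f:H^*(B')\to H^*(B')$ is not formal.
\end{Prop}

\begin{proof}
The degree of $f$ is $\dim B'-2$. By Poincar\'e duality, one summand of the complex is the map $H^2(B')\to H^2(B')^*$ given by the form $(\xi,\eta)=\int\xi\eta f$. The space $H^2(B')$ has the basis $E_1,\dots,E_p,x_0,x_1,\dots,x_m$.

For any $t'\in\mathbb Z_{\ge2}^m$, the push-forward of $\prod x_s^{t'_s+1}$ to $B$ is the alternant in the Chern roots of $U^*$ with exponents $(t'_1+1,\dots,t'_m+1,1,0)$, divided by the Vandermonde determinant. Call it $g$. By Weyl's dimension formula,
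$$g_0=(\Delta\Pi\Pi')(t'),\quad g_1=(\Delta\Pi)(t'),\quad g_2=\Delta(t'),\quad g_i=0\ \ (i\ge3).$$
Multiplying by $x_0$ does not change $g_i$, and multiplying by $\sum E_b$ multiplies $g_i$ by $-i$. Let $\varepsilon_1,\dots,\varepsilon_m$ be the unit vectors and let $\varepsilon_0=0$. For $0\le s\le m$ and $a\ne b$, Lemma~\ref{int} gives
\begin{gather*}
(x_0,x_s)=(\Delta\Pi\Pi')(t+\varepsilon_s),\qquad(E_a,x_s)=(\Delta\Pi+\Delta)(t+\varepsilon_s),\\
(E_a,E_b)=\Delta(t),\qquad\textstyle(E_a,\sum_cE_c)=-\Delta(t)(\Pi(t)+2)=0.
\end{gather*}
The last two equalities show that $(E_a,E_a)=\Delta(t)$ as well.

The bounds on the $t_i$ give $\Delta(t)\ne0$ and $\Pi'(t)\neq0$. Put $\gamma=1/(2\Pi'(t))$. Since $\Pi(t)=-2$, we have for $s\ge1$
$$\Pi(t+\varepsilon_s)+1=-\frac{t_s+2}{t_s}=\gamma\,(\Pi\Pi')(t+\varepsilon_s).$$
The outer terms also agree for $s=0$. So $E'_a=E_a-\gamma x_0$ is orthogonal to $x_0,\dots,x_m$, and
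$$(E'_a,E'_b)=(E'_a,E_b)=(1+\gamma)\Delta(t)\neq0\quad\text{for all }a,b.$$
Thus our complex has a summand $\kk^p\to\kk^p$ of rank one, where $\kk^p$ is the natural permutation module. Over a cyclic subgroup of order $p$, this is a complex of free modules. Its kernel has dimension $p-1$, so it has infinite projective dimension and cannot be a summand of a perfect complex. Hence the complex is not formal.
\end{proof}

\section{The tilting module conjecture for $SL_N$ with $p\ge3$}

\begin{Theorem}\label{tmc}
Suppose that $p$ is odd and $N\ge2p$. Then there is a restricted weight $\mu$ of $SL_N$ such that $T((p-1)\rho+\mu)$ is decomposable over the first Frobenius kernel.
\end{Theorem}

\begin{proof}
Suppose that (TM) holds. Take $n=2$ and $r=2p$ in \eqref{word}. Write $\bj=\bj'll$, and put $\bi=\bj'0^pll$. Let $\psi:X_{\bj0^p}\to X_\bi$ be the crossing which moves the last $p$ zeros past $ll$, and let $\psi'$ be its reverse. Let $f\in1_\bj R1_\bj$ be the $p$-th power of the product of the last two dots.

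By Lemma~\ref{basic}(b), $X_{0^p}$ is a sum of copies of $P=T(\sigma+(1^p))$. Let $L$ be the socle of $P$. By (TM) and Lemma~\ref{basic}, we have $X_\bi=X'\oplus X''$, where $m_L(X'')=0$ and $X'$ is a sum of modules $P\otimes T(\nu)^{(1)}$ with $\nu$ a partition of $r$. So the idempotent $e$ with image $X'$ and kernel $X''$ factors through a direct sum of modules $X_{\bw0^p}$, where $\bw$ has content $r\delta$.

We claim that every $G$-map $X_{\bw0^p}\to X_\bi$ factors through $\psi$. By Proposition~\ref{full} and (R1), it is a sum of maps which factor through shuffles $X_{\bw'0^p}\to X_\bi$. Here $\bw'$ is obtained from $\bi$ by deleting $p$ zeros. If these are not the last $p$ zeros, then $\bw'$ has a $0$ after its last $1$. It then has a prefix with more letters $1$ than $0$, so $X_{\bw'}=0$. This proves the claim. In the same way, every $G$-map $X_\bi\to X_{\bw0^p}$ factors through $\psi'$.

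Hence $e=\psi g\psi'$ for some $g\in\End_G(X_{\bj0^p})$. Since $m_L(e)=1$,
\begin{equation}\label{regular}
m_L(\psi'\psi)=m_L(\psi'\psi)\,m_L(g)\,m_L(\psi'\psi)
\end{equation}
on $m_L(X_{\bj0^p})=m_L(X_{0^p})\otimes W_\bj$, which is a sum of copies of $W_\bj$.

By Proposition~\ref{full}, symmetric polynomials of positive degree in the $p$ dots of $X_{0^p}$ are central and nilpotent in $\End_G(X_{0^p})$. So they act as zero on $m_L(X_{0^p})$. By (R3), it follows that $m_L(\psi'\psi)=\pm1\otimes f$. A diagonal matrix entry of \eqref{regular} now gives $f=fg'f$ for some $g'\in\End_\Gamma(W_\bj)=\End_G(X_\bj)$.

By Proposition~\ref{full}, we may take $g'\in R$. Since $N\ge r$, Proposition~\ref{sing} with $\mu=(p^r,0,\dots,0)$ shows that $f=fg'f$ on $1_\bj M_r$. But $g'$ commutes with $\mathfrak S_r$. So every invariant vector in the image of $f$ has an invariant preimage. This contradicts \eqref{copies} and Proposition~\ref{first}.
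\end{proof}

\section{Minimal tilting complexes of $G_1$-projective modules}

A module $\tilde Q(L)$ as in (HV) need not be tilting. In this section, we give the tools to compare it with tilting modules.

The bounded homotopy category of tilting modules is monoidally equivalent to the bounded derived category of $G$-modules. So each $G$-module $Y$ is quasi-isomorphic to a bounded complex of tilting modules whose differentials lie in the radical, that is, have no invertible component between indecomposable summands. This is the \textsf{minimal tilting complex} of $Y$; see \cite{Gr}. If $T(\lambda)$ occurs in it, then $\lambda$ is linked to, and bounded above by, the highest weight of a composition factor of $Y$.

\begin{Lemma}\label{minimal}
If $Y$ is $G_1$-projective, then so is every term of its minimal tilting complex $C^\bullet$.
\end{Lemma}

\begin{proof}
Otherwise, choose $\lambda$ maximal such that $T(\lambda)$ occurs in $C^\bullet$ and is not $G_1$-projective. Then $\langle\lambda,\alpha^\vee\rangle\le p-2$ for some simple root $\alpha$. Let $H$ be the corresponding Levi subgroup of semisimple rank one. Restrict tilting modules to $H$ and divide by the negligible morphisms. The target is a semisimple tensor category, whose simple objects are the $T_H(\nu)$ with $\langle\nu,\alpha^\vee\rangle\le p-2$. Applying this to tilting complexes and taking cohomology, we get a monoidal functor $\Sigma$ from $G$-modules to graded objects of this category. It kills all $G_1$-projective tilting modules.

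If $T_H(\lambda)$ is a summand of $T(\lambda')|_H$, then $\lambda'\ge\lambda$ and $T(\lambda')$ is not $G_1$-projective. So the copies of $T_H(\lambda)$ in $C^\bullet|_H$ come only from the copies of $T(\lambda)$, one from each. By minimality, the differentials between them become zero. Hence $\Sigma(Y)\ne0$.

Let $K$ be the kernel of $\St^*\otimes\St\otimes Y\to Y$, and let $Z$ be the $s$-th Steinberg module of $\Gamma$. For $s\gg0$, the module $\Hom_{G_1}(Y,K)\otimes Z$ has a good filtration, by the tensor identity and Kempf's vanishing theorem. So
$$\Ext^1_G(Y\otimes Z^{(1)},K\otimes Z^{(1)})=H^1(\Gamma,\Hom_{G_1}(Y,K)\otimes Z\otimes Z^*)=0.$$
Thus $Y\otimes Z^{(1)}$ is a summand of $\St^*\otimes\St\otimes Y\otimes Z^{(1)}$, and $\Sigma(Y)\otimes\Sigma(Z^{(1)})=0$. This forces $\Sigma(Z^{(1)})=0$.

Therefore $\ch Z^{(1)}$ is an integral combination of characters of negligible tilting $H$-modules. These vanish at $\alpha^\vee(\zeta)$, where $\zeta\in\mathbb C$ is a primitive $p$-th root of unity. But $\ch Z^{(1)}$ takes the value $\dim Z$ there, a contradiction.
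\end{proof}

In the rest of the paper, $\kappa\in\mathbb N^N$ is a partition with $\kappa_1\le p-2$. Let $\beta$ be its content, and put $P=T(\sigma+\kappa)$. We say that a word has \textsf{degree} $d$ if it has content $\beta+d\delta$. Let $\T_d$ be the category of finite direct sums of summands of the $X_\bi$ with $\bi$ of degree $d$. By Lemma~\ref{basic}(b), $\T_0$ consists of the sums of copies of $P$.

\begin{Lemma}\label{span}
Let $\bt$ and $\bi$ have degrees $d$ and $d+j$, where $j\ge0$. Modulo $G_1$-maps which factor through objects of $\T_0,\dots,\T_{d-1}$, the space $\Hom_{G_1}(X_\bt,X_\bi)$ is spanned by the maps $\varphi(-\otimes w)$, where $\bw$ has content $j\delta$, $w\in W_\bw$, and $\varphi\in\Hom_G(X_\bt\otimes W_\bw^{(1)},X_\bi)$.
\end{Lemma}

\begin{proof}
The $\Gamma$-module $\Hom_{G_1}(X_\bt,X_\bi)$ is tilting, since $X_\bt$ is a summand of $\St\otimes V^{\otimes c}$ for some $c$. It becomes polynomial after tensoring with a power of the determinant. Twist the evaluation map by this power, and apply Lemma~\ref{basic}(c). We see that every $G_1$-map $X_\bt\to X_\bi$ is a sum of maps
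$$v\mapsto(1\otimes\xi)\,\Phi(v\otimes u),\qquad\Phi\in\Hom_G(X_{\bs\bt},X_{\bs'\bi}),\quad u\in W_\bs,\quad\xi\in W_{\bs'}^*,$$
where the contents of $\bs$ and $\bs'$ are multiples of $\delta$.

By Proposition~\ref{full}, we may assume that $\Phi=(a'\otimes b')\tau(a\otimes b)\neq0$ as in (R2). Then $X_{\bs_1}$ and $X_{\bt_1}$ are non-zero. The contents of $\bs_1$ and $\bt_1$ are weakly decreasing and their sum is a multiple of $\delta$, so both are multiples of $\delta$.

If $\bt_1$ is non-empty, then our map factors through $b:X_\bt\to X_{\bt_2}\otimes W_{\bt_1}^{(1)}$, and $\bt_2$ has degree less than $d$. If $\bt_1$ is empty, then $\tau$ is the identity. Write $au=\sum u_2\otimes u_1\in W_{\bs_2}\otimes W_{\bs_1}$. Our map is then $v\mapsto\sum\xi(a'u_1)\,b'(bv\otimes u_2)$, which has the required form.
\end{proof}

For $d=j=0$, the lemma gives $\End_{G_1}(P)=\End_G(P)$. So $P$ is indecomposable over $G_1$. Let $L_0$ be its socle.

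\begin{Prop}\label{radical}
Let $L$ be a restricted simple module which is not isomorphic to $L_0$ over $G_1$. Then $m_L$ kills the radical of $\T_p$.
\end{Prop}

\begin{proof}
We may assume $m_L(\T_p)\neq0$. Let $d$ be minimal with $m_L(\T_d)\ne0$, so that $1\le d\le p$. Let $Y$ be the sum of all $X_\bt$ of degree $d$. Let $W$ be the sum of all $W_\bw$ with $\bw$ of content $(p-d)\delta$. Then $W$ is semisimple, being polynomial of degree less than $p$. Put $Z=Y\otimes W^{(1)}\in\T_p$.

As $Y$ is $G_1$-injective, $\End_{G_1}(Y)$ maps onto $\End_\kk(m_L(Y))$. By Lemma~\ref{span} with $j=0$, so does $\End_G(Y)$. Hence $\Gamma$ acts on $m_L(Y)$ by a character. The image of $\End_G(Z)$ in $\End_\kk(m_L(Z))$ is therefore the semisimple algebra $\End_\kk(m_L(Y))\otimes\End_\Gamma(W)$. So $m_L$ kills the radical of $\End_G(Z)$.

Let $X\in\T_p$. Every $G_1$-map $L\to X$ factors through $Y$. By Lemma~\ref{span}, $m_L(X)$ is spanned by the images of the $m_L(a)$ with $a\in\Hom_G(Z,X)$. Similarly, for every embedding $L\to X$ there is a $G_1$-map $X\to Y$ which is non-zero on $L$. By the contravariant dual of Lemma~\ref{span}, the maps $m_L(b)$ with $b\in\Hom_G(X,Z)$ have no common kernel.

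Now let $\varphi$ be a radical morphism in $\T_p$. Then $m_L(b\varphi a)=0$ for all such $a$ and $b$, and so $m_L(\varphi)=0$.
\end{proof}

\section{The Humphreys--Verma conjecture for $SL_N$ with $p\ge13$}

In this section, $p\ge13$ and $N\ge2p$. We keep the notation of Proposition~\ref{second}. Let $\kappa$ be the conjugate of $(t_1+1,\dots,t_m+1)$. It has $t_1+1<p$ non-zero parts, and $\kappa_1=m$. So we can define
$$\lambda=\sigma+(\kappa_1,\dots,\kappa_{t_1+1},\underbrace{p,\dots,p}_{p},0,\dots,0).$$
For a $G_1\mathbb T$-module $Y$, consider the natural map
$$\theta_Y:\ \A(Y)=(Y^{\mathfrak n^+})_\lambda\longrightarrow\A'(Y)=(Y/\mathfrak n^-Y)_\lambda.$$

\begin{Lemma}\label{theta}
Let $Q$ be an indecomposable projective $G_1\mathbb T$-module. If $Q\cong P$ over $G_1$, then $\theta_Q$ is bijective. Otherwise, $\theta_Q=0$.
\end{Lemma}

\begin{proof}
Both $\A(Q)$ and $\A'(Q)$ have dimension equal to the multiplicity of the baby Verma module $\hat Z(\lambda)$ in $Q$. By Proposition~\ref{sing}, the baby Verma factors of $P$ have highest weights $\sigma+w\kappa$ with $w\in\mathfrak S_N$. Among these, only $\sigma+\kappa$ is congruent to $\lambda$ modulo $p$. So for $Q=P\otimes p\nu$ both spaces vanish, unless $Q$ is the twist $P_\lambda$ with highest weight $\lambda$. In that case both are the highest weight space.

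Suppose $\theta_Q\ne0$. Then there are maps $\hat Z(\lambda)\to Q\to\hat Z'(\lambda)$ whose composite is non-zero in weight $\lambda$, where $\hat Z'(\lambda)$ is the dual baby Verma module. Now $\hat Z(\lambda)$ is a submodule of $P_\lambda$, and $\hat Z'(\lambda)$ is a quotient of it. As $Q$ is injective and projective, we get maps $P_\lambda\to Q\to P_\lambda$ whose composite is non-zero in weight $\lambda$, hence invertible. So $Q\cong P_\lambda$.
\end{proof}

Let $k_s$ be the number of parts of $\kappa$ equal to $s$. Put $\bk_s=0^{k_s}1^{k_s}\cdots(s-1)^{k_s}$ and $\bk=\bk_m\cdots\bk_1$. Write the word \eqref{word} as $\bj=\bj'l^m$, and define
$$\bi=\bj'\;\bk_m\,l\;\bk_{m-1}\,l\cdots\bk_1\,l,\qquad X=X_\bi\in\T_p.$$

\begin{Prop}\label{nonformal}
The group $\mathfrak S_p$ acts naturally on the restrictions of $\A$ and $\A'$ to $\T_p$, in such a way that $\theta$ is equivariant and the two-term complex $\theta_X$ is not formal.
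\end{Prop}

\begin{proof}
Let $A$ and $A'$ be the sums of the $\A(X_\bt)$ and of the $\A'(X_\bt)$, over all words $\bt$ of degree $p$. By Proposition~\ref{sing} and (R4),
$$A\cong M_p\circ K,\qquad A'\cong\Coind(M_p\boxtimes K'),$$
where $K$ and $K'$ are the products of the $S(\kappa_a)$ in opposite orders. Every word of $M_p$ ends with $l$, and this letter does not occur in $\beta$. So $1_{p\delta,\beta}A=M_p\boxtimes K$ and $1_{p\delta,\beta}A'=M_p\boxtimes K'$.

By Lemmas~\ref{basic}(c) and~\ref{theta}, $\theta$ is an isomorphism between these two subspaces. We use it to identify them. Then $\theta:A\to A'$ is the canonical map from the induced to the coinduced module. So it commutes with the action of $\mathfrak S_p$ on $M_p$. This action commutes with $R$, so it is natural on $\T_p$ by Proposition~\ref{full}.

Let $\psi:X_{\bj\bk}\to X_\bi$ be the shuffle which inserts the $\bk_s$ among the last $m$ letters of $\bj$, and let $\psi'$ be its reverse. In a word of $M_p$, each letter less than $m$ is followed later by a letter $m$. But no letter $m$ occurs in $\bi$ after $\bj'$. So this is the only way of writing $\bi$ as a shuffle of a word of $M_p$ with a word of $K$. By (R1), the maps
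$$\psi:1_{\bj\bk}A\to1_\bi A,\qquad\psi':1_\bi A'\to1_{\bj\bk}A'$$
are bijective. Hence $\theta_X$ is isomorphic to the action of $\psi'\psi$ on $1_\bj M_p\otimes1_\bk K$.

The only letter of $\bk$ adjacent to $l$ is $0$, since $m\le p-3$. The $s$-th letter of $\bj$ from the end crosses $k_s+\dots+k_m=t_s+1$ zeros. So (R3) expresses $\psi'\psi$ as a polynomial in the dots, which is symmetric in the dots of each block $0^{k_s}$. It becomes $\pm f$ when those dots are set to zero.

Counting shuffles gives $\dim1_\bk K=\prod_s(k_s!)^s$. Thus $1_\bk K$ is a simple module for the tensor product of the nil-Hecke algebras of the blocks of $\bk$. Symmetric polynomials of positive degree in any block therefore act on it as zero. It follows that $\psi'\psi=\pm f\otimes1$. Now apply \eqref{copies} and Proposition~\ref{second}.
\end{proof}

\begin{Theorem}\label{hv}
Suppose $p\ge13$ and $N\ge2p$. Then the first Frobenius kernel of $SL_N$ has a principal indecomposable module which is not the restriction of any rational $SL_N$-module.
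\end{Theorem}

\begin{proof}
Suppose that (HV) holds, and put
$$Y=\bigoplus_L\tilde Q(L)\otimes m_L(X)^{(1)},$$
where $L$ runs over restricted simple modules representing the simple $G_1$-modules other than $L_0$. Then
\begin{equation}\label{char}
\ch X=\ch Y+\ch P\cdot\ch m_{L_0}(X)^{(1)}.
\end{equation}

Let $C^\bullet$ be the minimal tilting complex of $Y$. By Lemma~\ref{minimal}, its indecomposable summands are modules $T(\sigma+\mu)$ with $\mu$ dominant. Each $\sigma+\mu$ is linked to, and bounded above by, the highest weight of a summand of $X$. So $\mu$ is a partition of content $\beta+p\delta$, and all $C^i$ lie in $\T_p$. Over $G_1\mathbb T$, the complex $C^\bullet$ is homotopy equivalent to $Y$, since all the modules involved are projective.

If $L\not\cong L_0$ over $G_1$, then $m_L(C^\bullet)$ has zero differential by Proposition~\ref{radical}. Hence $m_L(C^i)=0$ for $i\ne0$. So for $i\neq0$ the module $C^i$ is a sum of copies of $P$ over $G_1$, and $\theta_{C^i}$ is bijective by Lemma~\ref{theta}.

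By \eqref{char}, $\ch X-\ch C^0$ is an integral combination of the characters of the tilting modules $P\otimes T(\nu)^{(1)}$. So $X$ and $C^0$ have the same indecomposable summands, apart from summands on which $\theta$ is bijective. It follows that the cone of the chain map
$$\theta_{C^\bullet}:\A(C^\bullet)\longrightarrow\A'(C^\bullet)$$
is isomorphic to the two-term complex $\theta_X$ in the derived category of $\kk\mathfrak S_p$.

On the other hand, the image of $\theta$ is an additive functor on $G_1\mathbb T$-modules, and it vanishes on $Y$ by Lemma~\ref{theta}. So the image of $\theta_{C^\bullet}$ is an exact complex, and $\theta_{C^\bullet}$ is zero in the derived category. Its kernel and cokernel are concentrated in degree $0$. Therefore $\A(C^\bullet)$ is quasi-isomorphic to $\ker\theta_{C^0}$, and $\A'(C^\bullet)$ is quasi-isomorphic to $\coker\theta_{C^0}$. The cone is thus isomorphic to
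$$\ker\theta_{C^0}[1]\oplus\coker\theta_{C^0},$$
which is formal. This contradicts Proposition~\ref{nonformal}.
\end{proof}

Our proofs locate the counterexamples among the summands of explicit tilting modules, but they do not determine their highest weights. They leave open Donkin's conjecture in type $A$ for $p=2$, and the Humphreys--Verma conjecture for $p\le11$. It would also be interesting to know whether either conjecture can fail when $p\ge h$.

\end{document}
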